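\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\def\C{\mathbb{C}}
\def\Z{\mathbb{Z}}
\def\disk{\mathbb{D}}
\def\cdisk{\overline{\mathbb{D}}}
\def\Mc{\mathcal{M}}
\def\Fc{\mathcal{F}}
\def\Poly{\mathrm{Poly}}
\def\la{\lambda}
\def\eps{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}
\def\sm{\setminus}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\arsinh}{arsinh}

\begin{document}
\title{Bounded geometry of hyperbolic components}
\author{Claude}
\date{Autonomous unpublished manuscript}

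\subjclass[2020]{Primary 37F46; Secondary 37F10, 37F34, 37F50}
\keywords{Complex dynamics; hyperbolic component; multiplier; Mandelbrot set; quadratic differential}

\begin{abstract}
We show that the classical independence of the multipliers of non-repelling cycles of a polynomial persists for cycles of a common period whose multipliers have modulus less than $1+\eps$, provided that at most one of these multipliers is close to $1$. The number $\eps>0$ does not depend on the period. We deduce that every hyperbolic component of the Mandelbrot set is a round disk or a cardioid, up to scaling and uniformly bounded distortion. We also determine the size of every satellite component relative to its parent, up to an absolute factor, and prove local connectivity of the Mandelbrot set at a new class of infinitely renormalizable parameters.
\end{abstract}

\maketitle

\section{Introduction}

A polynomial is \emph{hyperbolic} if each of its critical orbits converges to an attracting cycle or to infinity. Such polynomials form an open set, whose components are the \emph{hyperbolic components}. Bounded hyperbolic components are well understood from the inside. Their boundaries are not, and Blokh, Ch\'eritat, Oversteegen and Timorin \cite{BCOT} single out the description of these boundaries as an important open problem. They locate cubic Siegel capture polynomials on such boundaries by pushing the multiplier of a neutral fixed point into the unit disk. This paper is about what happens when the fixed point is replaced with a cycle of arbitrary period, and one asks for estimates that do not depend on the period.

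The question is already of interest for the Mandelbrot set. By a theorem of Douady and Hubbard \cite{DH}, the multiplier of the attracting cycle maps each hyperbolic component conformally onto the unit disk. In computer pictures, all components look like round disks or cardioids. However, the theorem does not prevent components of high period from being long and thin. The assertion that they are \emph{uniform} quasidisks or quasicardioids is the first half of the bounded geometry conjecture stated in Dudko's survey \cite[Section 1]{Du}.

To control the shape of a component, one has to invert the multiplier on a definite neighborhood of the closed unit disk. Levin \cite{L1} inverted it on an explicit domain larger than the disk, but the margin decays exponentially with the period. The obstacles are the critical points of the multiplier, which were studied numerically in \cite{BG} and asymptotically in \cite{FG}. Near-neutral renormalization provides detailed information near the main cardioid \cite{DLS,DL}, and has recently been developed in higher degrees \cite{DLZ}. We are not aware of an earlier bound that applies to all components at once.

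We prove that, in every degree, the multiplier of a weakly repelling cycle has no critical points, where ``weakly'' does not depend on the period. We prove a similar statement for several cycles. It follows that all hyperbolic components of the Mandelbrot set have bounded shape, and that their sizes obey a uniform inverse square law. This settles the first half of the bounded geometry conjecture, with uniformity understood in the bi-Lipschitz sense.

The second half of the conjecture says that each component is comparable in size to the corresponding small copy of the Mandelbrot set. It would imply that the Mandelbrot set is locally connected, and we do not prove it. We do obtain local connectivity at all parameters that have infinitely many satellite renormalizations of sufficiently large relative period.

The proof starts with a method due to Thurston, Epstein \cite{Ep} and Levin \cite{L1,L2}. A critical point of the multiplier yields an invariant quadratic differential. If the cycle is weakly repelling, then almost no cancellation occurs when this differential is pushed forward. The new step is to look at the first return map near a \emph{typical} point of the cycle. If the period is $p$, then the return map has $O(p)$ critical values, and the differential has $O(p)$ zeros and poles. These are shared among $p$ points, so a typical point sees few of them. This gives enough compactness to pass to a limit without a priori bounds. We borrow a counting lemma from Benjamini and Schramm \cite{BS}. A related principle, that finitely many critical values cost a bounded amount of hyperbolic area, underlies Ye's proof of Sullivan's theorem \cite{Ye}.

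\section{Detailed statement of the results}

Let $\disk$ be the open unit disk, and let $B(z,r)$ be the open disk of radius $r$ about $z$. We write $a\asymp b$ if $a/b$ is bounded above and below by positive constants. Let $\Poly_d\cong\C^{d-1}$ be the space of monic centered polynomials of degree $d\ge2$. The \emph{period} of a cycle always means its exact period. A cycle whose multiplier is not $1$ persists under perturbation, and its multiplier is locally a holomorphic function on $\Poly_d$.

\begin{dfn}
Let $O$ be a cycle of $f$ whose period divides $p$. The \emph{$p$-multiplier} of $O$ is the derivative of $f^p$ at any point of $O$.
\end{dfn}

\begin{thmA}
For every $d\ge2$ and $\delta>0$, there is $\eps>0$ with the following property. Let $f\in\Poly_d$, let $p\ge1$, and let $O_1,\dots,O_k$ be distinct cycles of $f$ with periods dividing $p$ and with $p$-multipliers $\mu_i\ne0,1$. Suppose that:
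\begin{enumerate}
\item for each $i$, either $|\mu_i|\le1$, or $O_i$ has period $p$ and $|\mu_i|<1+\eps$;
\item the inequality $|\mu_i-1|<\delta$ holds for at most one $i$.
\end{enumerate}
Then the differentials $d\mu_1,\dots,d\mu_k$ are linearly independent at $f$. In particular, $k\le d-1$.
\end{thmA}

For non-repelling cycles, the bound on $k$ is the polynomial Fatou--Shishikura inequality \cite{Sh}, and the independence is also known \cite{Ep,L2}. For $k=1$, condition (2) is void, so $\eps$ depends only on $d$.

\begin{rem}
Both restrictions are needed, even for $d=2$. Near the cusp of a cardioid, two cycles of the same period have multipliers close to $1$. On the boundary of a component of large period $p$ attached to the main cardioid, a neutral cycle coexists with a repelling fixed point whose $p$-multiplier is close to $1$.
\end{rem}

Theorem A applies to the slices $\Fc_\la=\{\la z+bz^2+z^3\}$ studied in \cite{BCOT}. Let $|\la|\le1$ and $\la^p\ne0,1$. Then the multiplier $\mu$ of any cycle of period $p$ other than $\{0\}$ is a local coordinate on $\Fc_\la$, as long as $0<|\mu|<1+\eps$ and $|\mu-1|\ge\delta$. The same $\eps$ serves all periods and all Siegel and Cremer slices.

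The proof of Theorem A also gives a perturbation result.

\begin{thm}\label{t:perturb}
For every compact set $\mathcal K\subset\Poly_d$ and every $\delta>0$, there is $\eps>0$ with the following property. If $f\in\mathcal K$ has a cycle of any period $p$ with multiplier $\la$ such that $1<|\la|<1+\eps$, then some polynomial within distance $\delta$ of $f$ has an attracting cycle of period $p$.
\end{thm}

Now let $\Mc$ be the Mandelbrot set of the family $z^2+c$, and let $H\subset\Mc$ be a hyperbolic component. Write $c_H:\cdisk\to\overline H$ for the inverse of the multiplier of the attracting cycle. The point $c_H(1)$ is the \emph{root} of $H$. The component is \emph{satellite} if its root lies on the boundary of another component, and \emph{primitive} otherwise. For the main cardioid, $c_H$ is the map $c_0(\la)=\la/2-\la^2/4$. For a reduced fraction $r/m\in(0,1)$, let $H_{r/m}$ be the satellite component with root $c_H(e^{2\pi ir/m})$.

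\begin{thmB}
There is an absolute constant $\eps>0$ such that, for every hyperbolic component $H$ of $\Mc$, the map $c_H$ extends holomorphically to $B(0,1+\eps)$. There are two possibilities.
\begin{enumerate}
\item The component $H$ is satellite. Then the extension is univalent, and
$$
|c_H(\la)-c_H(\mu)|\asymp|\la-\mu|\diam H,\qquad
\frac{\diam H_{r/m}}{\diam H}\asymp\frac1{m^2}.
$$
\item The component $H$ is primitive. Then
$$
|c_H(\la)-c_H(\mu)|\asymp|c_0(\la)-c_0(\mu)|\diam H,\qquad
\frac{\diam H_{r/m}}{\diam H}\asymp\frac{\sin(\pi r/m)}{m^2}.
$$
\end{enumerate}
Here $\la,\mu\in\cdisk$, and all implied constants are absolute. In particular, $\sum_H(\diam H)^2<\infty$, so the diameters of hyperbolic components tend to zero as the period tends to infinity.
\end{thmB}

The infinitesimal form of the inverse square law, at the root of $H_{r/m}$, is due to Guckenheimer and McGehee \cite{GM}.

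The \emph{limb} $L_{r/m}(H)$ is the closure of the component of $\Mc\sm\{c_H(e^{2\pi ir/m})\}$ that contains $H_{r/m}$.

\begin{thmC}
There is an absolute constant $C$ with the following properties.
\begin{enumerate}
\item If $H$ has period $p$ and $m\ge Cp$, then $\diam L_{r/m}(H)\le C\frac pm\diam H$.
\item Let $z^2+c$ be infinitely renormalizable with periods $p_1<p_2<\cdots$. Suppose that, for infinitely many $n$, the $(n+1)$-st renormalization is a satellite of the $n$-th, and $p_{n+1}\ge Cp_n^2$. Then $\Mc$ is locally connected at $c$.
\end{enumerate}
\end{thmC}

Earlier explicit conditions of this kind are due to Levin \cite{L1,L3}, who needs growth of exponential type, and to Cheraghi and Shishikura \cite{CS}, who need quadratic growth and rotation numbers of high type at all levels. In Theorem C, there is no restriction on the numerators of the rotation numbers, nor on the remaining levels.

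\section{Multipliers and quadratic differentials}

The material of this section is essentially contained in \cite{Ep,L1,L2}. We include the short proofs.

\subsection{The differential of a cycle}
We identify a quadratic differential $q=q(z)\,dz^2$ with its coefficient. The push-forward of $q$ and that of the area density $|q|$ are
$$
f_*q=\sum_\psi\psi^*q,\qquad f_*|q|=\sum_\psi|\psi^*q|,
$$
where $\psi$ runs through the local branches of $f^{-1}$, and $\psi^*q=(q\circ\psi)(\psi')^2$. Other densities are pushed forward in the same way.

Let $O=\{z_j\}$ be a cycle of $f$ with multiplier different from $0$ and $1$, indexed so that $f(z_j)=z_{j+1}$. There is a unique differential
$$
q_O=\sum_j\left(\frac1{(z-z_j)^2}+\frac{b_j}{z-z_j}\right)dz^2
$$
such that $f^*q_O-q_O$ is holomorphic at all points of $O$. Indeed, this condition is the linear system $b_j=f'(z_j)b_{j+1}+f''(z_j)/f'(z_j)$, which is uniquely solvable because the multiplier is not $1$.

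For the rest of this section, let $q=\sum_ia_iq_{O_i}$, where the $O_i$ are distinct cycles with multipliers $\la_i\ne0,1$. Let $P$ be the polynomial of degree at most $d-2$ such that $(q-P)/f'$ is holomorphic at the critical points of $f$. Set $\phi=f_*(P\,dz^2)$. Tangent vectors to $\Poly_d$ are polynomials $h$ of degree at most $d-2$.

\begin{lem}\label{l:formula}
We have $q=f_*q-\phi$ and
\begin{equation}\label{e:deriv}
\sum_ia_i\,d\log\la_i(h)=-\frac1{2\pi i}\oint\frac{Ph}{f'}\,dz,
\end{equation}
where the integral is taken over a large circle. If $\sum a_i\,d\log\la_i=0$, then $P=0$ and $q(z)=O(z^{-3})$ at infinity.
\end{lem}

\begin{proof}
For a generic $y$, consider the rational function
$$
z\mapsto\frac{q(z)-P(z)}{f'(z)(f(z)-y)}.
$$
It is holomorphic at the critical points and is $O(z^{-2})$ at infinity. Its residues at $f^{-1}(y)$ add up to $f_*q(y)-\phi(y)$. Since $q-f^*q$ is holomorphic at $z_j$, the residue at $z_j$ equals the residue of $q(w)/(w-y)$ at $w=z_{j+1}$. These residues add up to $-q(y)$. This proves the first formula.

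Let $\dot z_j$ be the velocity of $z_j\in O_i$ in the family $f+th$. Let $v$ be the vector field equal to the constant $\dot z_j$ near each $z_j$. Near $z_j$,
$$
\frac h{f'}+v-f^*v=\frac{h+f'\dot z_j-\dot z_{j+1}}{f'}.
$$
This field vanishes at $z_j$. Its derivatives at the points of $O_i$ add up to $d\log\la_i(h)$. The residues of $q\cdot(v-f^*v)$ along $O_i$ add up to zero. Hence the left-hand side of \eqref{e:deriv} is the sum of the residues of $qh/f'$ at the poles of $q$. As $qh/f'=O(z^{-2})$, formula \eqref{e:deriv} follows from the residue theorem.

The pairing between $P$ and $h$ in \eqref{e:deriv} is nondegenerate: if $P\ne0$, take $h=z^{d-2-\deg P}$. Finally, let $P=0$. Since $q=O(z^{-1})$, we have $q=f_*q=O(|z|^{-2+1/d})$, so $q=O(z^{-2})$. Then $f_*$ divides the coefficient of $z^{-2}$ by $d$, and this coefficient must vanish.
\end{proof}

\subsection{The defect}
Define the densities
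$$
D_k=f^k_*|q|+\sum_{i<k}f^i_*|\phi|-|q|=\sum_{i<k}f^i_*D_1 .
$$
We call them \emph{defects}. They measure the cancellation in the identity $q=f^k_*q-\sum_{i<k}f^i_*\phi$. By the triangle inequality, $D_k\ge0$. For every branch $\psi$ of $f^{-k}$ and every $p\ge k$,
\begin{gather}
f^k_*|q|\le|q|+D_k,\qquad|\psi^*q|+|q-\psi^*q|\le|q|+D_k,\label{e:tri}\\
D_k+f^k_*D_{p-k}=D_p.\label{e:add}
\end{gather}

\begin{lem}\label{l:defect}
Let $U$ be a disk that contains the filled Julia set and satisfies $f^{-1}(U)\subset U$. If $P=0$, we also allow $U=\C$. Then
$$
\int_UD_p\le p\kappa,\qquad\text{where}\quad\kappa=2\pi\sum_i|a_i|\log|\la_i|+\int_U|\phi|.
$$
\end{lem}

\begin{proof}
Remove from $U$ the disks of a small radius $t$ about the poles of $q$, and call the remaining set $U_t$. Then $\int_{U_t}f_*|q|=\int_{f^{-1}(U_t)}|q|$. Near $z_j\in O_i$, the set $f^{-1}(U_t)$ omits approximately the disk of radius $t/|f'(z_j)|$. So $z_j$ contributes $2\pi|a_i|\log|f'(z_j)|+o(1)$ to $\int_{U_t}(f_*|q|-|q|)$. All other contributions are non-positive. Letting $t\to0$, we get $\int_UD_1\le\kappa$. It remains to note that $\int_Uf^i_*D_1\le\int_UD_1$.
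\end{proof}

\section{Preliminaries to Theorem A}

\subsection{Finite sets in the plane}
We use the following result.

\begin{thm}[{\cite[Lemma 2.3]{BS}}]\label{t:BS}
For every $R>1$, there is $C(R)$ with the following property. Let $O\subset\C$ be a finite set with at least two points, and let $s\ge2$. For $z\in O$, set $\ell(z)=\dist(z,O\sm\{z\})$. Call $z$ \emph{$(R,s)$-supported} if, for every disk $B$ of radius $\ell(z)/R$, the set $O\cap B(z,R\ell(z))\sm B$ has at least $s$ points. Then the proportion of $(R,s)$-supported points in $O$ is at most $C(R)/s$.
\end{thm}

Suppose that $z_n\in O_n$ and that, for every integer $R\ge2$, there is $s(R)$ such that no $z_n$ is $(R,s(R))$-supported. Let $r_n\le\ell(z_n)$. Then every limit of the sets $(O_n-z_n)/r_n$ has at most one accumulation point in $\C$. In particular, it is countable.

\subsection{The natural scale of a cycle}
Let $O=\{z_j\}$ be a cycle of period $p$ with multiplier $\la$, where $1\le|\la|\le2$. Set $g=f^p$. Let $r_j$ be the largest radius such that $g$ is univalent on $B(z_j,r_j)$ and has no fixed point there other than $z_j$. The disks $B(z_j,r_j/2)$ are pairwise disjoint.

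\begin{lem}\label{l:scale}
For $0\le k\le p$, the map $f^k$ is univalent on $B(z_j,r_j)$, and $r_{j+k}\asymp|(f^k)'(z_j)|\,r_j$ with absolute constants.
\end{lem}

\begin{proof}
The first claim holds because $g=f^{p-k}\circ f^k$. By the Koebe theorem, there is an absolute $a>0$ such that $g$ maps $B=B(z_j,ar_j)$ into $B(z_j,r_j)$. Since $g\circ f^k=f^k\circ g$, the map $g$ is univalent on $f^k(B)$ and has only one fixed point there. Thus $r_{j+k}\ge\frac a4|(f^k)'(z_j)|r_j$. The opposite inequality follows by applying this to $z_{j+k}$ and $p-k$.
\end{proof}

Set $\rho(z)=\dist(z,O)$. Partition the plane into Borel sets $V_j$, the \emph{Voronoi cells}, so that $\rho(z)=|z-z_j|$ on $V_j$. For $R\ge2$, let $N_j(R)$ be the union of the following sets:
\begin{itemize}
\item the set of $z\in B(z_j,Rr_j)$ with $\rho(z)\ge r_j/R$;
\item the cells $V_i$ such that $z_i\in B(z_j,Rr_j)$ and $r_i\ge r_j/R$.
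\end{itemize}

\begin{lem}\label{l:overlap}
The number of sets $N_j(R)$ containing a given point is bounded in terms of $R$.
\end{lem}

\begin{proof}
If $z$ lies in the first set, then $r_j/R\le\rho(z)\le Rr_j$. If $V_i$ is one of the listed cells, then $r_j/R\le r_i\le Rr_j$. In either case, $r_j$ is determined up to a bounded factor, and $z_j$ lies within $Rr_j$ of a given point. As the disks $B(z_j,r_j/2)$ are disjoint, there are boundedly many such $j$.
\end{proof}

\subsection{An energy estimate}
For a real function $u$, consider the conformally invariant density
$$
e(u)=\frac{|\nabla u|^2}{1+u^2}=|\nabla\arsinh u|^2 .
$$

\begin{lem}\label{l:energy}
Let $q$ be a nonzero rational function of degree $n$, let $M>0$, and set $u=\log(|q|\rho^2/M)$. Then $\int_\C e(u)\le C(n+p)$ with an absolute constant $C$.
\end{lem}

\begin{proof}
We have
$$
\log\rho=\sum_j\log|z-z_j|-\max_j\sum_{i\ne j}\log|z-z_i|.
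$$
Both terms are subharmonic in $\C$, with Riesz masses at most $2\pi p$. Hence the Laplacian of $u$ on the Riemann sphere is a measure of total variation $\|\Delta u\|=O(n+p)$. For a smooth function $v$ on the sphere,
$$
\int e(v)=-\int\arctan(v)\,\Delta v\le\frac\pi2\|\Delta v\|.
$$
Apply this to smoothings of $u$ obtained by averaging over small rotations, and use the Fatou lemma.
\end{proof}

\begin{lem}\label{l:harm}
Let $\Omega$ be a domain. Let $v_n$ be functions that, on each compact subset of $\Omega$, are eventually harmonic and have bounded $\int e(v_n)$. Suppose that, on some compact subset, $\min v_n$ is bounded above and $\max v_n$ is bounded below. Then the sequence $v_n$ is locally bounded in $\Omega$.
\end{lem}

\begin{proof}
Let $\overline{B(z,2t)}\subset\Omega$. By the Cauchy--Schwarz inequality, $\arsinh v_n$ has bounded oscillation on some circle about $z$ of radius between $t$ and $2t$. By the maximum principle, it has bounded oscillation on $B(z,t)$. So it has bounded oscillation on every compact subset of $\Omega$, and the claim follows.
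\end{proof}

\section{Proof of Theorem A}

We argue by contradiction, using sequences of polynomials of a fixed degree $d$. We omit the index of the sequence and pass to subsequences freely.

\begin{dfn}\label{d:bad}
A sequence of data $(f,p,O,q,U)$ is \emph{degenerating} if the following holds.
\begin{enumerate}
\item The cycle $O$ of $f\in\Poly_d$ is repelling and has period $p$. Its multiplier $\la$ converges to a point of the unit circle.
\item We have $q=q_O+\sum a_iq_{O_i}$, where the sum runs over at most $d-1$ other cycles, with periods dividing $p$. If $\la\to1$, then their $p$-multipliers stay away from $1$.
\item Either $P=0$ and $U=\C$, or else $f$ stays in a compact set, $p\to\infty$, and $U$ is a fixed sufficiently large disk.
\item The number $\kappa$ of Lemma \ref{l:defect} satisfies $\kappa\to0$ and $\kappa=O(|\la-1|)$.
\end{enumerate}
\end{dfn}

\begin{thm}\label{t:main}
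There are no degenerating sequences.
\end{thm}

Until the end of the proof of Theorem \ref{t:main}, we fix a degenerating sequence and set $g=f^p$. Note that all poles of $q$ are fixed points of $g$. Since $\kappa$ is used only as an upper bound, we may increase it slightly and assume that $\kappa>0$.

\subsection{A typical point of the cycle}
By Lemma \ref{l:scale} and the Koebe theorem, there are absolute constants $t,t'>0$ such that, for $0\le k\le p$, the map $f^k$ sends the annulus
$$
A_i=\{tr_i/2<|z-z_i|<2tr_i\}
$$
univalently into $\{t'r_{i+k}<|z-z_{i+k}|<r_{i+k}/2\}$. Set
$$
M=\max_i\ \max_{|z-z_i|=tr_i}|z-z_i|^2|q(z)|,\qquad u=\log(|q|\rho^2/M).
$$
The function $(z-z_i)^2q(z)$ is holomorphic on $B(z_i,r_i)$ and equals $1$ at $z_i$. So $M\ge1$.

Let $Z$ consist of the zeros and poles of $q$ and the critical values of $g$. It has $O(p)$ points. Consider the sum of the counting measure on $Z$, the density $e(u)$, and the density $D_p/\kappa$ restricted to $U$. By Lemmas \ref{l:defect} and \ref{l:energy}, this measure has total mass $O(p)$.

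By Lemma \ref{l:overlap} and Theorem \ref{t:BS}, for each integer $R\ge2$ there is $s(R)$ with the following property. For all but at most $2^{-R}p/10$ indices $j$, the measure of $N_j(R)$ is at most $s(R)$, and $z_j$ is not $(R,s(R))$-supported. (The last condition is void if $p=1$.) Choose an index $j$ that has these properties for all $R$. If $U\ne\C$, then $\sum r_i^2$ is bounded, so we may also require that $r_j\to0$.

Change the coordinate affinely so that $z_j=0$ and $r_j=1$. Divide $q$, $\phi$ and the defects by $M$, keeping the same notation. Now $u=\log(|q|\rho^2)$, and $U$ exhausts the plane. Writing $N(R)=N_j(R)$, we have, for every fixed $R$,
\begin{equation}\label{e:typical}
\#(Z\cap N(R))=O(1),\quad\int_{N(R)}e(u)=O(1),\quad\int_{N(R)\cap U}D_p=O(\kappa).
\end{equation}

The sets $O$ and $Z$ converge to closed sets $O_\infty\subset Z_\infty$. By the remark following Theorem \ref{t:BS}, the set $O_\infty$ is countable. Every compact subset of $\C\sm O_\infty$ eventually lies in some $N(R)$. So $Z_\infty$ is countable too, and $\Omega=\C\sm Z_\infty$ is connected.

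\begin{lem}\label{l:Q}
The differentials $q$ converge locally uniformly in $\Omega$ to a nowhere vanishing holomorphic differential $Q$. The function $z^2Q(z)$ extends holomorphically to $\disk$.
\end{lem}

\begin{proof}
We apply Lemma \ref{l:harm} to $\log|q|=u-2\log\rho$. On compact subsets of $\Omega$, the function $\log\rho$ and its gradient are bounded. So the energy bound follows from \eqref{e:typical}. By the choice of $M$, we have $|z^2q|\le1$ on $B(0,t)$.

On the other hand, let $i$ be an index at which the maximum $M$ is attained. By the mean value inequality, $\int_{A_i}|q|$ is bounded away from zero. Map $A_i$ into $\{t'<|z|<1/2\}$ by a suitable $f^k$. By \eqref{e:tri}, \eqref{e:add} and \eqref{e:typical},
$$
\int_{A_i}|q|\le\int_{t'<|z|<1/2}|q|+O(\kappa).
$$
Fix a circle in $\Omega$ about $0$ of radius between $1/2$ and $1$. By the maximum principle, the maximum of $|z^2q|$ on this circle is bounded away from zero.

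Thus $\log|q|$ is locally bounded in $\Omega$. The last claim follows from the maximum principle.
\end{proof}

\subsection{The limit of the return map}
The next lemma already disposes of the case in which $\la$ stays away from $1$.

\begin{lem}\label{l:id}
The maps $g$ converge to the identity locally uniformly in $\C$. In particular, $\la\to1$, and $g$ has a fixed point on the unit circle.
\end{lem}

\begin{proof}
Let $\psi$ be the branch of $g^{-1}$ fixing $0$. Since $g$ is univalent on $\disk$, the maps $\psi$ converge near $0$ to a univalent map $\Psi$ with $|\Psi'(0)|=1$. By \eqref{e:tri} and \eqref{e:typical},
$$
|\Psi^*Q|+|Q-\Psi^*Q|=|Q|.
$$
So the meromorphic function $\Psi^*Q/Q$ takes values in $[0,1]$ and is therefore constant. Its value at $0$ is a power of $\Psi'(0)$. Hence $\Psi^*Q=Q$.

A disk compactly contained in $\Omega$ eventually contains no critical values of $g$, so all branches of $g^{-1}$ are univalent on it. By the Koebe theorem, $\Psi$ continues analytically along every path in $\Omega$, and each continuation is a nonconstant limit of branches of $g^{-1}$. The identity $\Psi^*Q=Q$ persists wherever $\Psi(z)\in\Omega$, since the remaining points form a closed countable set.

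Suppose that two different continuations $\Psi_1$, $\Psi_2$ are defined at the same point. Then \eqref{e:tri} and \eqref{e:typical} give
$$
2|Q|=|\Psi_1^*Q|+|\Psi_2^*Q|\le|Q|,
$$
which is absurd. So $\Psi$ is single-valued on $\Omega$. It is injective by the Hurwitz theorem, because $g\circ\psi$ is the identity. Closed countable sets are removable for conformal maps, so $\Psi$ is a M\"obius transformation.

It follows that $g\to\Psi^{-1}$ off a closed countable set, hence on arbitrarily large circles. By the maximum principle, the polynomials $g$ converge in all of $\C$. Thus the limit is the rotation $z\mapsto(\lim\la)z$.

In particular, $g$ is eventually univalent on any fixed disk. Since $r_j=1$, the map $g$ has a fixed point on the unit circle. So the rotation is the identity.
\end{proof}

From now on, $\psi$ is the branch of $g^{-1}$ that tends to the identity. Set $\xi=\psi-\mathrm{id}$ and $\beta=\max_{|z|\le1/2}|\xi|$. By the Cauchy estimate, $|\la-1|=O(\beta)$, and hence $\kappa=O(\beta)$.

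\begin{lem}\label{l:X}
The functions $\xi/\beta$ converge to an entire function $X\not\equiv0$ with at least two distinct zeros. The differential $Q$ is meromorphic in $\C$, and its poles belong to $O_\infty$. The function
$$
S=-(XQ'+2X'Q)
$$
is entire. If $E\subset\C$ is a closed set and, for some fixed $R$, every compact subset of $E$ eventually lies in $N(R)$, then
\begin{equation}\label{e:finite}
\int_E|Q|\,\bigl(|W|-\re W\bigr)<\infty,\qquad\text{where}\quad W=S/Q.
\end{equation}
\end{lem}

\begin{proof}
Set $w=1-\psi^*q/q$. This function tends to $0$ in $\Omega$. By \eqref{e:tri},
\begin{equation}\label{e:w}
|q|\,(|w|-\re w)\le|q|\,(|w|+|1-w|-1)\le D_p.
\end{equation}
The function $|w|-\re w$ is subharmonic. By \eqref{e:typical} and \eqref{e:w}, it is $O(\beta)$ on compact subsets of $\Omega$. So $\re w/\beta$ is locally bounded below. On a small disk in $\Omega\cap B(0,1/2)$, we have $w=O(\beta)$ by the definition of $\beta$. Hence $w/\beta$ is locally bounded in $\Omega$.

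Let $\Phi$ be a local primitive of $\sqrt q$. Then $|\Phi\circ\psi-\Phi|\asymp|\xi|$, and
$$
(\Phi\circ\psi-\Phi)'=(\sqrt{1-w}-1)\sqrt q=O(\beta).
$$
Integrating along paths, we see that $\xi/\beta$ is locally bounded in $\Omega$. By the maximum principle, it is locally bounded in $\C$. The limit $X$ is not identically zero. By Lemma \ref{l:id}, it vanishes at $0$ and at a point of the unit circle.

The functions $\xi^2q$ are holomorphic on any fixed disk. So $X^2Q$ is entire, and $Q$ is meromorphic. A pole of $Q$ is a limit of poles of $q$, whose $p$-multipliers tend to $1$ by Lemma \ref{l:id}. By Definition \ref{d:bad}(2), these poles belong to $O$.

The polar parts of $q$ are invariant under $g$. Therefore $(q-\psi^*q)/\beta$ is holomorphic on any fixed disk, and its limit $S$ is entire. Finally, $w/\beta\to W$, and \eqref{e:finite} follows from \eqref{e:typical}, \eqref{e:w} and the Fatou lemma.
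\end{proof}

\subsection{Symmetries}
Let $0\le k\le p$, where $k$ may vary along the sequence. The map $f^k$ is eventually univalent on any fixed disk, because $g$ is. By the Koebe theorem, $(f^k-f^k(0))/(f^k)'(0)$ tends to the identity. We regard $f^k$ as a chart near the point $f^k(0)$ of the cycle. The next lemma says that all these charts show the same picture.

\begin{lem}\label{l:same}
Uniformly in $k$, the following holds in the chart $f^k$. The set $O$ converges to $O_\infty$, the vector field $(g-\mathrm{id})/\beta$ converges to $-X$, and $q$ converges to $Q$ in $\Omega$.
\end{lem}

\begin{proof}
If $x$ is bounded and $f^k(x)\in O$, then $g(x)\in O$. So $g(x)$ is fixed by $g$, and $x=g(x)\in O$ by univalence. The second claim holds because $f^k$ commutes with $g$.

For the third claim, let $\varphi=f^k\circ\psi$. This is a branch of $f^{-(p-k)}$. By \eqref{e:tri}, \eqref{e:add} and \eqref{e:typical}, the differentials $\varphi^*q$ converge in $\Omega$, and the ratio of the limit to $Q$ takes values in $[0,1]$. So this ratio is a constant $\theta\le1$.

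Next, $\psi$ is the composition of $\varphi$ with a branch of $f^{-k}$. By \eqref{e:tri} and \eqref{e:add},
$$
|\psi^*q|\le|\varphi^*q|+\varphi^*D_k\le|\varphi^*q|+D_p .
$$
Since $\psi^*q\to Q$, we get $\theta=1$.
\end{proof}

Let $\Gamma$ be the set of limits of those sequences $f^k$, $0\le k<p$, for which $f^k(0)$ stays bounded.

\begin{lem}\label{l:group}
The set $\Gamma$ is a group acting simply transitively on $O_\infty$ and preserving the vector field $X$ and the differential $Q$. It is either a finite group of rotations or an infinite cyclic group of translations.
\end{lem}

\begin{proof}
Let $f^k(0)$ be bounded. For $k\ne0$, we have $r_{j+k}\le|f^k(0)|$. So $(f^k)'(0)$ is bounded by Lemma \ref{l:scale}, and $f^k$ tends to a map $z\mapsto az+b$. If $|a|<1$, then $f^k$ maps a large disk about $0$ into itself. This is impossible, as $0$ is a repelling periodic point. So $|a|\ge1$ and $r_{j+k}\asymp1$.

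In particular, each bounded set contains boundedly many points of $O$, and distinct points have distinct limits. We may therefore assume that all the corresponding sequences $f^k$ converge.

The limit of $f^{p-k}$ is inverse to the limit of $f^k$. Thus $\Gamma$ is an abelian group of isometries acting simply transitively on the discrete set $O_\infty$. By Lemma \ref{l:same}, it preserves $X$ and $Q$. It cannot contain two independent translations, since $X$ is a nonconstant entire function.
\end{proof}

We now make one more affine change of coordinate.
\begin{itemize}
\item If $\Gamma$ is finite, place a fixed point of $\Gamma$ at the origin and set $\zeta=z$. We call $\zeta=\infty$ an \emph{end}.
\item If $\Gamma$ is infinite, arrange that $O_\infty=\Z$ and set $\zeta=e^{2\pi iz}$. Now both $\zeta=0$ and $\zeta=\infty$ are ends.
\end{itemize}
Let $\widehat X(\zeta)$, $\widehat Q(\zeta)$ and $\widehat S(\zeta)$ be the coefficients of the vector field $X$ and of the quadratic differentials $Q$ and $S$ in the coordinate $\log\zeta$. Then
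\begin{equation}\label{e:ode}
\widehat X\,\widehat S=-\zeta\frac d{d\zeta}\bigl(\widehat X^2\widehat Q\bigr).
\end{equation}

\begin{lem}\label{l:ends}
The functions $\widehat X$, $\widehat Q$ and $\widehat S$ are meromorphic at each end. If $\widehat X$ has a pole at an end, then $\widehat S$ vanishes there.
\end{lem}

\begin{proof}
Let $E$ be the whole plane if $\Gamma$ is finite, and the strip $|\re z|\le2$ otherwise. The set $E$ is covered by the Voronoi cells of finitely many points of $O_\infty$. So, for some fixed $R$, every compact subset of $E$ eventually lies in $N(R)$. Hence \eqref{e:finite} holds. By \eqref{e:typical}, the function $\widehat Q$ has finitely many zeros and poles, and $\int_Ee(u_\infty)<\infty$, where $u_\infty=\lim u$.

By symmetry, it suffices to treat the end $\zeta=\infty$. Near this end, $\widehat Q=\zeta^le^{h(\zeta)}$ with $l\in\Z$ and $h$ holomorphic, and $u_\infty=\re h+O(\log|\zeta|)$. Suppose that $h$ has a nonzero Laurent coefficient of positive index. The mean of $\re h$ over the circles $|\zeta|=\mathrm{const}$ is constant. So, for some $a>0$, the function $\re h$ takes values above $a|\zeta|$ and below $-a|\zeta|$ on each large circle. Then $\arsinh u_\infty$ oscillates by at least $1$ on each such circle, and $\int_Ee(u_\infty)=\infty$. This contradiction shows that $\widehat Q$ is meromorphic at the end.

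By \eqref{e:finite} and subharmonicity, $|W|-\re W$ has at most polynomial growth in $\zeta$. A one-sided polynomial bound on $\re W$ forces all Laurent coefficients of $W$ of large index to vanish. So $W$ and $\widehat S=W\widehat Q$ are meromorphic at the end. By \eqref{e:ode}, the derivative of $\widehat X\widehat Q^{1/2}$ has polynomial growth. Hence $\widehat X$ is meromorphic at the end too.

Let $\widehat X\sim a\zeta^n$ with $n\ge1$. If $l=-2n$, then \eqref{e:ode} gives $\widehat S=O(\zeta^{-n})$. Otherwise $W\sim-(l+2n)a\zeta^n$. In this case, $|W|-\re W\ge|W|$ on about half of each large circle. By \eqref{e:finite}, the meromorphic function $\widehat S$ is integrable with respect to the area in the coordinate $\log\zeta$. So it vanishes at the end.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:main}]
Suppose first that $\Gamma$ is finite. By Lemmas \ref{l:X} and \ref{l:ends}, the function $X$ is a polynomial of degree at least two. So $\widehat X=X/z$ has a pole at infinity, and $\widehat S=z^2S$ vanishes there. As $S$ is entire, $S=0$. Thus $Q$ is a nonzero multiple of $1/X^2$, and all zeros of $X$ belong to $O_\infty$.

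There are at least two zeros, so $\Gamma$ is nontrivial. The invariant vector field $X$ vanishes at the fixed point of $\Gamma$. But this point is not in $O_\infty$, where $\Gamma$ acts freely. This is a contradiction.

Suppose now that $\Gamma$ is infinite. Let $f^k$ tend to the translation by $1$. Join each point $z\in O$ to $f^k(z)$ by a segment. By Lemma \ref{l:same}, near any of these segments and at its scale, the set $O$ looks like $\Z$, and consecutive points are joined. If two segments meet, apply this observation to the longer one. We see that the segments form pairwise disjoint simple closed polygons.

Let $\gamma$ be the polygon through $0$, and let $m$ be its number of sides. Note that $m\to\infty$. Replacing $z$ by $-z$ and $k$ by $p-k$ if necessary, we may assume that the interior of $\gamma$ lies to the left of $\gamma$.

\medskip
\noindent\textbf{Claim.} \emph{The differential $q$ has no poles inside $\gamma$.}
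\medskip

Indeed, $g'\to1$ uniformly on $\gamma$, hence also inside $\gamma$. By Definition \ref{d:bad}(2), a pole inside $\gamma$ belongs to $O$. Then the whole polygon $\gamma'$ through this pole lies inside $\gamma$, far from $\gamma$ in comparison with the sides of $\gamma'$. Some iterate $f^i$ with $i<p$ maps $\gamma$ to a curve close to $\gamma'$. So the polynomial $f^i$ maps the interior of $\gamma$ into itself. This is impossible, because the interior contains a repelling periodic point. The Claim is proved.

\medskip

Let $l$ and $n$ be the orders of $\widehat Q$ and $\widehat X$ at $\zeta=0$. Fix a large $y>0$ such that the line $\operatorname{Im}z=y$ lies in $\Omega$. Transport the segment $[iy,1+iy]$ to the $m$ vertices of $\gamma$ by the charts of Lemma \ref{l:same}. After small adjustments, these arcs form a positively oriented smooth Jordan curve inside $\gamma$. Its tangent makes one full turn.

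By Lemma \ref{l:same}, the argument of $q$ makes $ml-2$ turns along this curve, and the argument of $g-\mathrm{id}$ makes $mn+1$ turns. Both functions are holomorphic inside, so both numbers are non-negative. Hence
$$
l\ge1,\qquad n\ge0 .
$$

By \eqref{e:ode}, the function $\widehat S$ vanishes at $\zeta=0$. Moreover, $\widehat X$ is a nonzero polynomial with $\widehat X(1)=0$, so it has a pole at infinity. By Lemma \ref{l:ends}, the function $\widehat S$ vanishes at infinity as well. It is holomorphic in $\C\sm\{0\}$, so $\widehat S=0$. By \eqref{e:ode}, the product $\widehat X^2\widehat Q$ is a nonzero constant. But it vanishes at $\zeta=0$, a contradiction.
\end{proof}

\subsection{Independence and perturbation of multipliers}

\begin{proof}[Proof of Theorem A]
Suppose that the theorem fails for some $d$ and $\delta$. Then there are counterexamples with $\eps\to0$. In each of them, choose a relation $\sum a_i\,d\log\la_i=0$ with nonzero coefficients that involves at most $d$ of the cycles. Here $\la_i$ is the multiplier of $O_i$. Set $q=\sum a_iq_{O_i}$ and $U=\C$. By Lemma \ref{l:formula}, we have $P=0$.

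At least one cycle in the relation is repelling. Indeed, otherwise $\kappa\le0$, and $D_1=0$ by Lemma \ref{l:defect}. Then the rational function $f^*q/q$ is positive almost everywhere, hence constant. So the set of double poles of $q$ is finite, non-empty and completely invariant. Such a set consists of critical points, whereas our cycles contain none.

Let $O$ be the cycle for which $|a_i|\log|\la_i|$ is maximal, and let $\la$ be its multiplier. Divide $q$ by the coefficient of $q_O$. Then $O$ is repelling, so it has period $p$ and $|\la|\to1$. Moreover, $\kappa\le2\pi d\log|\la|$. If $\la\to1$, then the other $p$-multipliers are at distance at least $\delta$ from $1$. We have obtained a degenerating sequence, contrary to Theorem \ref{t:main}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:perturb}]
For a fixed $p$, the claim follows from compactness. Indeed, consider a convergent sequence of cycles with $|\la|\searrow1$ on one irreducible component of the variety of cycles of period $p$. The multiplier is nonconstant on this component, and hence is an open map. So it suffices to treat large $p$.

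For every $A>0$, there is $\eps_0>0$ such that
$$
\|d\log\la\|\ge\min(\eps_0,A|\la-1|)
$$
whenever $\dist(f,\mathcal K)\le1$, $p\ge1/\eps_0$ and $1<|\la|<1+\eps_0$. Indeed, for $q=q_O$, formula \eqref{e:deriv} gives
$$
\int_U|\phi|\le\int_U|P|=O(\|d\log\la\|).
$$
So a sequence of counterexamples would be degenerating.

Now let $1<|\la|<1+\eps$ with $\eps<\eps_0$, and let $L$ be the principal logarithm of $\la$. Move $L$ to the imaginary axis along the shortest arc of the circle $|L|=\mathrm{const}$. This arc has length $O(\min(\eps,|L|))$, and $|e^L-1|\asymp|L|$ on it. Lift the arc to $\Poly_d$, always moving orthogonally to the level sets of the multiplier. The lift has length $O(\eps/\eps_0+1/A)$. This is less than $\min(\delta,1)/2$ if we choose $A$ large and then $\eps$ small.

At the endpoint, the cycle is neutral with multiplier different from $1$. By Theorem A, an arbitrarily small further perturbation makes it attracting.
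\end{proof}

\section{The shape of hyperbolic components}

In this section, we prove Theorem B. We need two known results.

\begin{thm}[\cite{DH}; see also {\cite[Section 6]{Mi}}]\label{t:DH}
For each hyperbolic component $H$ of $\Mc$, the map $c_H$ is injective on $\cdisk$ and extends holomorphically to some neighborhood of $\cdisk$. If $H$ is satellite, then $c_H'(1)\ne0$. If $H$ is primitive, then $c_H'$ has a simple zero at $1$.
\end{thm}

\begin{thm}[\cite{BE}]\label{t:BE}
Let a rational map $g$ have a fixed point of multiplier $1$ with one attracting petal, whose immediate basin contains just one critical point. Let $\iota$ be the residue of $dz/(z-g(z))$ at the fixed point. Then $\re(1-\iota)>1/\pi^2$.
\end{thm}

Write $\eps(\delta)$ for the constant of Theorem A with $d=2$, and set $\eps_1=\eps(1/2)$.

\begin{lem}\label{l:extend}
Each map $c_H$ extends holomorphically to $B(0,1+\eps_1)$, and $c_H'(\la)\ne0$ there for $\la\ne1$. Let $\delta>0$. If $\la\ne\mu$ have moduli less than $1+\min(\eps_1,\eps(\delta))$ and $c_H(\la)=c_H(\mu)$, then both $\la$ and $\mu$ are at distance at most $\delta$ from $1$.
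\end{lem}

\begin{proof}
Let $p$ be the period of $H$. Let $\mathcal X$ be the normalization of the affine curve of pairs consisting of a parameter $c$ and a cycle of period $p$. As $c\to\infty$, all multipliers tend to infinity. So the multiplier is a proper map from $\mathcal X$ to $\C$. By Theorem A with $k=1$, it is an unbranched covering over the annulus $1<|\la|<1+\eps_1$.

By Theorem \ref{t:DH}, the section of this map defined by $H$ is single-valued near the inner boundary of the annulus. So it extends to $B(0,1+\eps_1)$. Where the multiplier is not $1$, the function $c$ is a local coordinate on $\mathcal X$. Hence $c_H'\ne0$ there.

Suppose that $c_H(\la)=c_H(\mu)$ and $|\la-1|>\delta$. Since $c_H$ is open, we may perturb $\la$ and $\mu$ and assume that neither is $0$ or $1$. Then one quadratic polynomial has two cycles satisfying the hypotheses of Theorem A. This contradicts the bound $k\le1$.
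\end{proof}

Normalize the maps $c_H$ by setting
$$
F_H=\frac{c_H-c_H(0)}{c_H'(0)}.
$$

\begin{lem}\label{l:compact}
The maps $F_H$ form a locally bounded family on $B(0,1+\eps_1)$. Every limit $F$ of these maps is injective on $\cdisk$. For a limit over satellite components, $F'$ has no zeros. For a limit over primitive components, its only zero is a simple zero at $1$.
\end{lem}

\begin{proof}
By the Koebe theorem, the family is locally bounded on $\disk$, and $F_H(B(0,1/2))\supset B(0,1/8)$. By Lemma \ref{l:extend}, we have $|F_H|\ge1/8$ outside $B(0,1/2)$. The first claim now follows from the Montel theorem. The claims about $F'$ follow from Theorem \ref{t:DH}, Lemma \ref{l:extend} and the Hurwitz theorem.

Suppose that $F(\la)=F(\mu)$ for distinct $\la,\mu\in\cdisk$, where $\la\ne1$. By the Hurwitz theorem, the approximating maps identify pairs of points tending to $\la$ and $\mu$. This contradicts Lemma \ref{l:extend} with $\delta=|\la-1|/2$.
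\end{proof}

\begin{proof}[Proof of Theorem B]
By Lemma \ref{l:compact} and the Koebe theorem, $\diam H\asymp|c_H'(0)|$, and $H$ contains a disk of comparable radius. The components are disjoint and lie in a bounded set, so $\sum(\diam H)^2<\infty$.

In the satellite case, every limit $F$ is injective on $\cdisk$ and has no critical points. So it is univalent on a neighborhood of $\cdisk$. By compactness, all the maps $F_H$ are univalent on a common disk $B(0,1+\eps)$. The first estimate in (1) follows from the Koebe theorem.

Now let $H$ be primitive. By Lemma \ref{l:compact}, we have $|F_H(\la)-F_H(\mu)|\asymp|\la-\mu|$ on $\cdisk\times\cdisk$ outside any fixed neighborhood of $(1,1)$. Near $1$, write
$$
F_H(e^x)=F_H(1)+a\bigl(x^2+bx^3+O(x^4)\bigr).
$$
By Lemma \ref{l:compact}, we have $|a|\asymp1$, and both $b$ and the error term are uniformly bounded.

The map $x\mapsto F_H(e^x)$ identifies $x$ with $x^*=-x-bx^2+O(x^3)$. The numbers $e^x$ and $e^{x^*}$ are the multipliers of the two cycles that merge at the root. Hence the residue of the parabolic point at the root is
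$$
\iota=\lim_{x\to0}\left(\frac1{1-e^x}+\frac1{1-e^{x^*}}\right)=1-b.
$$
By Theorem \ref{t:BE}, we have $\re b>1/\pi^2$.

Let $\re x\le0$ and $\re y\le0$, and let $t=|x|+|y|$ be small. Then
$$
\frac{F_H(e^x)-F_H(e^y)}{a(x-y)}=x+y+b(x^2+xy+y^2)+O(t^3).
$$
We claim that the modulus of the right-hand side is comparable to $|x+y|+t^2$. This is clear if $|x+y|$ is much larger than $t^2$. Otherwise $y=-x+O(t^2)$ and $\re x=O(t^2)$, so that
$$
x^2+xy+y^2=-t^2/4+O(t^3).
$$
The real part of the right-hand side is then at most $-t^2/(4\pi^2)+O(t^3)$, and the claim follows. The same estimates hold for the main cardioid. This proves the first estimate in (2).

It remains to compare $H$ with $H'=H_{r/m}$. Set $\omega=e^{2\pi ir/m}$. Near the root of $H'$, let $\la$ and $\mu$ be the multipliers of the cycles that are attracting in $H$ and in $H'$, respectively. Let $p$ be the period of $H$. The sum
$$
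\frac1{1-\la^m}+\frac m{1-\mu}
$$
is the sum of the residues of $dz/(z-f^{pm}(z))$ in a small fixed disk about the parabolic point. So it stays bounded as the parameter tends to the root. It follows that $|d\mu/d\la|=m^2$ at the root, which is the formula of \cite{GM}. Therefore
$$
\diam H'\asymp|c_{H'}'(1)|=|c_H'(\omega)|/m^2 .
$$
By the estimates already proved, $|c_H'(\omega)|\asymp\diam H$ if $H$ is satellite, and $|c_H'(\omega)|\asymp|\omega-1|\diam H$ if $H$ is primitive. Since $|\omega-1|=2\sin(\pi r/m)$, the proof is complete.
\end{proof}

\section{Limbs of the Mandelbrot set}

In this section, we prove Theorem C. We use the following standard facts. The last of them is the Pommerenke--Levin--Yoccoz inequality.

\begin{thm}[\cite{Hu,Mi}]\label{t:PLY}
Let $H$ be a hyperbolic component of period $p$. The limb $L_{r/m}(H)$ with the point $c_H(e^{2\pi ir/m})$ removed is connected and open in $\Mc$. The cycle that is attracting in $H$ has a continuous extension over the limb. At every point of the limb, its multiplier has a logarithm within distance $(2p\log2)/m$ of $2\pi ir/m$.
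\end{thm}

\begin{proof}[Proof of Theorem C]
By Theorem \ref{t:PLY}, the limb lifts to a connected subset of the curve $\mathcal X$ from the proof of Lemma \ref{l:extend}. If $m\ge Cp$ and $C$ is large, then the multiplier maps this subset into a disk $B\subset B(0,1+\eps_1/2)$ of radius $O(p/m)$.

The image of the section defined by $H$ is a component of the part of $\mathcal X$ lying over $B(0,1+\eps_1)$. The lifted limb meets this component, so it is contained in it. Thus $L_{r/m}(H)\subset c_H(B)$. By Lemma \ref{l:compact}, we have $|c_H'|=O(\diam H)$ on $B$. This proves (1).

Under the hypotheses of (2), let $H_n$ be the main hyperbolic component of the copy of $\Mc$ of period $p_n$ that contains $c$. For infinitely many $n$, the point $c$ lies in a limb of $H_n$ with denominator $m=p_{n+1}/p_n\ge Cp_n$. It is not the point at which the limb is attached, since that parameter is parabolic. So these limbs are connected neighborhoods of $c$ in $\Mc$. By (1) and Theorem B, their diameters tend to zero.
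\end{proof}

\begin{thebibliography}{BCOT}

\bibitem[BG]{BG} A. Belova, I. Gorbovickis, \emph{Critical points of the multiplier map for the quadratic family}, Exp. Math. \textbf{31} (2022).

\bibitem[BS]{BS} I. Benjamini, O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. \textbf{6} (2001), no. 23.

\bibitem[BCOT]{BCOT} A. Blokh, A. Ch\'eritat, L. Oversteegen, V. Timorin, \emph{Location of Siegel capture polynomials in parameter spaces}, arXiv:1809.02586.

\bibitem[BE]{BE} X. Buff, A. Epstein, \emph{A parabolic Pommerenke--Levin--Yoccoz inequality}, Fund. Math. \textbf{172} (2002), 249--289.

\bibitem[CS]{CS} D. Cheraghi, M. Shishikura, \emph{Satellite renormalization of quadratic polynomials}, arXiv:1509.07843.

\bibitem[DH]{DH} A. Douady, J. H. Hubbard, \emph{\'Etude dynamique des polyn\^omes complexes I, II}, Publ. Math. d'Orsay (1984--85).

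\bibitem[Du]{Du} D. Dudko, \emph{On the MLC Conjecture and the Renormalization Theory in Complex Dynamics}, arXiv:2512.24171.

\bibitem[DLZ]{DLZ} D. Dudko, Y. Luo, R. Zhang, \emph{Multicritical pseudo-Siegel bounds and the optimality of the Brjuno condition for all neutral polynomials}, arXiv:2610.37468.

\bibitem[DL]{DL} D. Dudko, M. Lyubich, \emph{Uniform a priori bounds for neutral renormalization}, arXiv:2210.09280.

\bibitem[DLS]{DLS} D. Dudko, M. Lyubich, N. Selinger, \emph{Pacman renormalization and self-similarity of the Mandelbrot set near Siegel parameters}, J. Amer. Math. Soc. \textbf{33} (2020), 653--733.

\bibitem[Ep]{Ep} A. Epstein, \emph{Infinitesimal Thurston rigidity and the Fatou--Shishikura inequality}, arXiv:math/9902158.

\bibitem[FG]{FG} T. Firsova, I. Gorbovickis, \emph{Equidistribution of critical points of the multipliers in the quadratic family}, Adv. Math. \textbf{380} (2021).

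\bibitem[GM]{GM} J. Guckenheimer, R. McGehee, \emph{A proof of the Mandelbrot $N^2$ conjecture}, Institut Mittag-Leffler report (1984).

\bibitem[Hu]{Hu} J. H. Hubbard, \emph{Local connectivity of Julia sets and bifurcation loci: three theorems of J.-C. Yoccoz}, in: Topological Methods in Modern Mathematics, Publish or Perish (1993), 467--511.

\bibitem[L1]{L1} G. Levin, \emph{Multipliers of periodic orbits of quadratic polynomials and the parameter plane}, Israel J. Math. \textbf{170} (2009), 285--315.

\bibitem[L2]{L2} G. Levin, \emph{Multipliers of periodic orbits in spaces of rational maps}, Ergodic Theory Dynam. Systems \textbf{31} (2011), 197--243.

\bibitem[L3]{L3} G. Levin, \emph{Rigidity and non-local connectivity of Julia sets of some quadratic polynomials}, Comm. Math. Phys. \textbf{304} (2011), 295--328.

\bibitem[Mi]{Mi} J. Milnor, \emph{Periodic orbits, external rays and the Mandelbrot set: an expository account}, Ast\'erisque \textbf{261} (2000), 277--333.

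\bibitem[Sh]{Sh} M. Shishikura, \emph{On the quasiconformal surgery of rational functions}, Ann. Sci. \'Ecole Norm. Sup. \textbf{20} (1987), 1--29.

\bibitem[Ye]{Ye} Z. Ye, \emph{Hyperbolic area of Fatou components and new proofs of no-wandering-domain theorems}, arXiv:2609.23834.

\end{thebibliography}

\end{document}
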